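\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\TT{\mathbb{T}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\PI{\mathbf{P}}
\def\1{\mathbf{1}}
\def\dd{\mathfrak{d}}
\let\eps=\varepsilon
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Poisson law for resonances of random samples]{Poisson law for the resonances of large random samples in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model on $\ZZ^d$, $d\ge2$, with the random potential switched off outside a convex sample of size $L$. Near an energy of the localized regime, we prove that the positions and logarithmic widths of the narrow resonances, suitably rescaled, converge to a Poisson process as $L\to\infty$. This extends a one-dimensional theorem of Klopp to all dimensions. The intensity is expressed through a norm on $\RR^d$, which we construct and which gives the exact rate of decay of the Green function inside the spectrum.
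\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A wave placed in a disordered medium may stay trapped forever. In this localized regime the spectrum is well understood: it is pure point, the eigenfunctions decay exponentially, and the eigenvalues of a large sample obey Poisson statistics. A real sample, however, is surrounded by free space. Its bound states leak out and become resonances, that is, complex energies whose imaginary parts (the widths) are inverse lifetimes.

We consider on $\ell^2(\ZZ^d)$ the operator $H_L=\Delta+V\1_\Lambda$, where $V$ is an i.i.d.\ potential and $\Lambda$ is a discretization of a dilated convex set $L\Omega$. The setting is described in Section~\ref{sec:assumptions}. Given an energy $E_0$, we ask for the limit law of the points
\[
\Big(L^d(\Re z-E_0),\ -\frac{\log|\Im z|}{2L}\Big),
\]
where $z$ runs over the narrow resonances of $H_L$. Our main result is that the limit is a Poisson process. The second coordinate is distributed as the distance from a uniform point of $\Omega$ to $\partial\Omega$, measured in a deterministic norm.

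For $d=1$ this was proved by Klopp \cite{klopp}, and the norm is given by the Lyapunov exponent. Resonance widths of localized samples have also been much studied in physics, in one and several dimensions (see \cite{ks} and the review \cite{kottos}). To our knowledge the limit theorem was open for every $d\ge2$. For closed samples, the Poisson law is due to Molchanov \cite{molchanov} in dimension one and to Minami \cite{minami} in general. Killip and Nakano \cite{kn} and Germinet and Klopp \cite{gk} obtained the joint law of the eigenvalues and the localization centers.

These results describe the real parts. To find the widths one needs the exact rate of decay of the Green function, whereas the theory of localization gives only upper bounds. Below the spectrum the Green function is positive and satisfies a multiplicative triangle inequality, which leads to the Lyapunov norms of Sznitman \cite{sznitman} and Zerner \cite{zerner}. Inside the spectrum, different paths interfere and may cancel. Lower bounds are then delicate even on a strip, where transfer matrices are available (see Goldsheid and Sodin \cite{gs}). We observe that $G(x,y)G(y,x')/G(x,x')$ is, up to sign, the logarithmic derivative of a M\"obius function of $V_y$. So the triangle inequality survives up to a random error with uniformly bounded moments. This is enough to prove that
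\[
|G(0,y;E)|=e^{-\gamma_E(y)+o(|y|)}
\]
for a norm $\gamma_E$ (see Section~\ref{sec:rate} for the precise statement).

There is a second difficulty which is absent when $d=1$. A wave which reaches the boundary of the sample need not escape, since it may be evanescent outside. We rule this out by sending a wave packet onto the boundary and moving the resulting lower bound along a short path, by the same triangle inequality. This estimate also shows that the boundary creates no narrow resonances of its own.

\section{Assumptions}\label{sec:assumptions}

Let $d\ge2$ and $(\Delta\psi)(x)=\sum_{|y-x|=1}\psi(y)$ on $\ell^2(\ZZ^d)$. Let $(V_x)_{x\in\ZZ^d}$ be i.i.d.\ real random variables and $H=\Delta+V$. For $B\subset\ZZ^d$, we write $H_B$ for the restriction of $H$ to $\ell^2(B)$, and $G_B(z)=(H_B-z)^{-1}$. We assume the following.

\begin{itemize}
\item[(A1)] \underline{Regularity}: $V_0$ has a bounded density $\rho$ with compact support.
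\item[(A2)] \underline{Localization}: there are a bounded open interval $J$ and constants $s\in(0,1)$, $C,\mu>0$ such that
\[
\EE|G_B(x,y;z)|^s\le Ce^{-\mu|x-y|}
\]
for every finite $B$, all $x,y\in B$, and all $z$ with $\Re z\in J$ and $0\le\Im z\le1$.
\item[(A3)] \underline{Reference energy}: $E_0\in J\cap(-2d,2d)$ is not one of the thresholds $2d-4j$, $j\in\ZZ$. The integrated density of states of $H$ has a derivative $n_0>0$ at $E_0$.
\item[(A4)] \underline{Shape}: $\Omega\subset\RR^d$ is a bounded open convex set containing $0$. Either its boundary is $C^1$, or it is a box with sides parallel to the axes.
\end{itemize}
Condition (A2) is the fractional moment bound of Aizenman and Molchanov \cite{am}. An example is given in Section~\ref{sec:appl}.

Set $Q=L\Omega\cap\ZZ^d$. Let $\partial_+$ be the set of sites outside $Q$ with a neighbor in $Q$, let $\partial_-$ be the set of sites in $Q$ with a neighbor outside $Q$, and let $\partial=\partial_-\cup\partial_+$. The sample consists of $Q$ and its neighbors:
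\[
\Lambda=Q\cup\partial_+,\qquad H_L=\Delta+V\1_\Lambda .
\]
For $\Im z>0$ let $R(z)$ be the compression of $(\Delta-z)^{-1}$ to $\ell^2(\Lambda)$. By Lemma~\ref{lem:free}, it extends analytically to a disc $\{|z-E_0|<c_0/L\}$, on which
\begin{equation}\label{eq:R}
\|R(z)\|+\|R'(z)\|\le L^C .
\end{equation}
Viewing $V$ as a diagonal matrix on $\Lambda$, the compression of $(H_L-z)^{-1}$ to $\ell^2(\Lambda)$ is
\begin{equation}\label{eq:M}
M=R(1+VR)^{-1}=(1+RV)^{-1}R,\qquad\text{and}\qquad(1+VR)^{-1}=1-VM .
\end{equation}
This continues $M$ meromorphically to the disc. The \emph{resonances} of $H_L$ are the zeros of $\det(1+VR(z))$ in the disc, counted with multiplicity. They satisfy $\Im z\le0$. We call a resonance \emph{narrow} if $|\Im z|\le e^{-\sqrt L}$.

Let $K$ denote either $M(z)$, or $G_B(z)$ for some $B\supset\Lambda$. It is a symmetric matrix. Let $P=G_Q(z)\1_Q\Delta\1_{\partial_+}$, and use the index $+$ for the block $\partial_+$. The resolvent identity gives
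\begin{equation}\label{eq:block}
K_{Q+}=-PK_{++},\qquad K_{QQ}=G_Q-PK_{+Q}=G_Q+PK_{++}P^{t}.
\end{equation}

Throughout, $a>0$ is fixed but arbitrary, $L$ is large, and
\[
I=[E_0-aL^{-d},E_0+aL^{-d}].
\]
It is convenient to make the energy random as well. We write $\PI$ for the law of $(V,E)$, where $E$ is uniform in $I$ and independent of $V$. The Borel transform of a finite measure has boundary values almost everywhere, and they belong to weak $L^1$ (see e.g.\ \cite{aw}). Hence, for any self-adjoint operator $H'$ on a subset of $\ZZ^d$, possibly depending on $V$,
\begin{equation}\label{eq:weak}
\PI\big(|(H'-E-i0)^{-1}(x,y)|>t\big)\le CL^d/t .
\end{equation}
The constants $c,C>0$ do not depend on $L$ and may change from line to line.

\section{Poisson law for the narrow resonances}

Let $\gamma=\gamma_{E_0}$ be the norm given by Theorem~\ref{thm:rate}, and set
\[
\dd(\xi)=\min_{\xi'\in\partial\Omega}\gamma(\xi'-\xi),\qquad\xi\in\overline\Omega .
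\]
Let $\nu$ be the law of $\dd(\xi)$ when $\xi$ is uniform in $\Omega$.

\begin{theorem}\label{THM}
Assume (A1)--(A4). As $L\to\infty$, the point process formed by the points
\[
\Big(n_0|Q|(\Re z-E_0),\ -\frac{\log|\Im z|}{2L}\Big),\qquad z\text{ a narrow resonance of }H_L,
\]
converges in distribution, for the vague topology on $\RR\times[0,\infty]$, to the Poisson process with intensity $\mathrm{Leb}\otimes\nu$.
\end{theorem}

\subsection{A Poisson limit for the closed sample}

We use the following result.

\begin{theorem}[Minami \cite{minami}]\label{thm:minami}
Under (A1), for a finite set $B$ and an interval $I'$, the probability that $H_B$ has at least two eigenvalues in $I'$ is at most $C|B|^2|I'|^2$. Under (A1)--(A3), if $B$ is a cube whose side tends to infinity, the points $n_0|B|(E-E_0)$, where $E$ runs over the eigenvalues of $H_B$, converge to the Poisson process of intensity one on $\RR$.
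\end{theorem}

To pass from a typical energy to an eigenvalue we use spectral averaging \cite{sw}. It states that if $\mathcal B\subset\RR$ is a Borel set which does not depend on $V_x$, then
\begin{equation}\label{eq:average}
\int\langle\delta_x,\1_{\mathcal B}(H_B)\delta_x\rangle\,\rho(V_x)\,dV_x\le\|\rho\|_\infty\,\mathrm{Leb}(\mathcal B).
\end{equation}
Let $V^x$ be the potential obtained from $V$ by replacing $V_x$ with an independent copy $V_x'$.

\begin{lemma}\label{lem:average}
Let $B\subset Q$ and let $(E_j,\psi_j)$ be an orthonormal eigenbasis of $H_B$. For each $x\in B$, let $\mathcal G_x$ be a measurable set of pairs $(V,E)$. Outside an event of probability at most $CL^{-d}\sum_{x\in B}\PI(\mathcal G_x^c)$, for each $E_j\in I$ there is a site $x$ with $\psi_j(x)\ne0$ and $(V^x,E_j)\in\mathcal G_x$.
\end{lemma}

\begin{proof}
The set $\mathcal B_x=\{E\in I:(V^x,E)\notin\mathcal G_x\}$ does not depend on $V_x$, and its mean length is $|I|\,\PI(\mathcal G_x^c)$. The number of $E_j\in I$ with no such site is at most $\sum_x\sum_j|\psi_j(x)|^2\1_{\mathcal B_x}(E_j)$. Apply \eqref{eq:average}.
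\end{proof}

By (A2) and Markov's inequality we may fix $p$ so large that, uniformly in $B\subset Q$, the condition
\begin{equation}\label{eq:loc}
E\notin\sigma(H_B)\quad\text{and}\quad|G_B(y,y';E)|\le L^pe^{-\mu|y-y'|}\quad\text{for all }y,y'\in B
\end{equation}
holds with $\PI$-probability $1-o(1)$. Suppose that $\psi_j(x)\neq0$ and that $(V^x,E_j)$ satisfies \eqref{eq:loc}. Writing $G_B^x$ for the resolvent associated with $V^x$, the eigenvalue equation gives
\begin{equation}\label{eq:rankone}
\psi_j=-(V_x-V'_x)\,\psi_j(x)\,G^x_B(E_j)\delta_x .
\end{equation}
Hence $|\psi_j(y)|\le CL^pe^{-\mu|x-y|}$. We call \emph{center} of $\psi_j$ a site $x_j$ where $|\psi_j|$ is maximal. It follows that $|x-x_j|\le C\log L$.

The next statement is a version, for our domains, of results in \cite{kn,gk}.

\begin{proposition}\label{pro:closed}
Let $E_j$ be the eigenvalues of $H_Q$ and $x_j$ their centers. The points $(n_0|Q|(E_j-E_0),x_j/L)$ converge to the Poisson process on $\RR\times\overline\Omega$ whose intensity is the product of Lebesgue measure and the uniform probability on $\Omega$.
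\end{proposition}

\begin{proof}
Fix $\theta>0$ and consider the cells of the grid $\theta\ZZ^d$ whose closure lies in $\Omega$. In the $L$-dilate of each cell take a lattice cube $Q_i$ of side $\lfloor\theta L\rfloor$, so that these cubes are disjoint. The operators $H_{Q_i}$ are independent. By Theorem~\ref{thm:minami}, their eigenvalues, centered at $E_0$ and multiplied by $n_0|Q|$, converge to independent Poisson processes of intensity $\theta^d/|\Omega|$. With probability $1-o(1)$, the eigenvalues in $I$ of $\bigoplus_iH_{Q_i}$ are therefore simple and $L^{-d-1}$-separated. The same holds for $H_Q$, by the first part of Theorem~\ref{thm:minami}.

Call a site \emph{interior} if it lies in some $Q_i$, at distance at least $\sqrt L$ from the complement of $Q_i$. Apply Lemma~\ref{lem:average} to $B=Q$ and to each $B=Q_i$, defining $\mathcal G_x$ by \eqref{eq:loc} if $x$ is interior and setting $\mathcal G_x=\emptyset$ otherwise. With probability at least $1-C\theta-o(1)$, every eigenfunction of these operators with energy in $I$ decays exponentially around an interior site.

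Restricting such an eigenfunction of $H_Q$ to the cube $Q_i$ containing its center, we see that $H_{Q_i}$ has an eigenvalue within $e^{-c\sqrt L}$ of $E_j$. Conversely, extending an eigenfunction of $H_{Q_i}$ by zero, we find an eigenvalue of $H_Q$ within $e^{-c\sqrt L}$ of its energy. By separation this is a bijection between the two sets of eigenvalues, away from the endpoints of $I$. As $a$ is arbitrary, the result follows on letting $L\to\infty$ and then $\theta\to0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{THM}]
The following holds with probability $1-o(1)$. The eigenvalues $E_j\in I$ of $H_Q$ are simple and $L^{-d-1}$-separated. By Proposition~\ref{pro:direct}, there is $\kappa\ge d+2$ such that each disc $\{|z-E_j|<L^{-\kappa}\}$ contains exactly one resonance $z_j$. This resonance is narrow and
\[
L^d(\Re z_j-E_j)=o(1),\qquad-\frac{\log|\Im z_j|}{2L}=\dd(x_j/L)+o(1).
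\]
The discs are disjoint. By Proposition~\ref{pro:converse}, every narrow resonance with $|\Re z-E_0|\le aL^{-d}/2$ lies in one of them. Since $a$ is arbitrary and $\dd$ is continuous, the theorem follows from Proposition~\ref{pro:closed}.
\end{proof}

\section{Estimates on cancellations}

The estimates of this section do not use localization.

\begin{lemma}\label{lem:mobius}
Let $F$ be a quotient of two affine functions with complex coefficients. Then $\PP(|F'(V_0)|>t|F(V_0)|)\le8\|\rho\|_\infty/t$ for all $t>0$.
\end{lemma}

\begin{proof}
If $F$ is not identically zero, there are $\alpha,\alpha'\in\CC$ such that $|F'(v)/F(v)|\le|v-\alpha|^{-1}+|v-\alpha'|^{-1}$.
\end{proof}

By Cramer's rule, $G_B(x,x';E)$ is such a function of $V_y$, and its derivative is $-G_B(x,y)G_B(y,x')$. Thus, for $B$ finite and $E$ real,
\begin{equation}\label{eq:triangle}
\PP\big(|G_B(x,y)G_B(y,x')|>t|G_B(x,x')|\big)\le C/t .
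\end{equation}
Similarly, let $E\in I$, let $\Phi\in\ell^2(\Lambda)$ be nonrandom, and let $\Psi=(1+R(E)V)^{-1}\Phi$. The inverse exists almost surely, because the determinant is a polynomial in $V$ equal to $1$ at $V=0$. Then $\Psi(x)$ is a quotient of affine functions of $V_y$, with derivative $-M(x,y)\Psi(y)$. Hence
\begin{equation}\label{eq:triangle2}
\PP\big(|M(x,y;E)\Psi(y)|>t|\Psi(x)|\big)\le C/t,\qquad x,y\in\Lambda .
\end{equation}

Next comes an elementary estimate of Cartan type. A polynomial is \emph{multiaffine} if it has degree at most one in each variable.

\begin{lemma}\label{lem:poly}
Let $F$ be a multiaffine polynomial in $m$ of the variables $V_x$, and let $\alpha\neq0$ be any of its coefficients. Then $\EE|F|^{-1/2}\le C^m|\alpha|^{-1/2}$.
\end{lemma}

\begin{proof}
By (A1), $\EE|\alpha_1V_0+\alpha_0|^{-1/2}\le C\max(|\alpha_0|,|\alpha_1|)^{-1/2}$ for all $\alpha_0,\alpha_1\in\CC$. Conclude by induction on $m$.
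\end{proof}

Recall the Schur complement formula. If $N\subset B$ is finite, the compression of $G_B(z)$ to $N$ is the inverse of
\begin{equation}\label{eq:schur}
S=H_N-z-\Sigma,\qquad\Sigma=\1_N\Delta\,G_{B\setminus N}(z)\,\Delta\1_N .
\end{equation}
The matrix $\Sigma$ does not depend on $(V_x)_{x\in N}$. Its rows and columns vanish at the sites with no neighbor in $B\setminus N$. For $N\subset\Lambda$ the same formula holds for $M(E)$, $\PI$-almost surely, with $G_{B\setminus N}(z)$ replaced by the resolvent at $E+i0$ of the restriction of $H_L$ to $\ZZ^d\setminus N$.

\begin{lemma}\label{lem:lower}
Let $B$ be finite and $E\in J$. If $x$ and $y$ are at graph distance $n<\infty$ in $B$, then $\EE|G_B(x,y;E)|^{-1/4}\le C^{n+1}$.
\end{lemma}

\begin{proof}
Let $\pi$ be a shortest path from $x$ to $y$ in $B$. Let $N$ consist of $\pi$ and its neighbors in $B$, and let $N'$ be the set of neighbors of $N$ in $B\setminus N$. Both sets have at most $C(n+1)$ elements. By \eqref{eq:schur}, $G_B(x,y)=F/\det S$, where $F$ is a cofactor of $S$.

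The polynomial $F$ is multiaffine in $(V_u)_{u\in N}$. The coefficient of $\prod_{u\in N\setminus\pi}V_u$ is the corresponding cofactor of the submatrix of $S$ indexed by $\pi$. This submatrix is tridiagonal with off-diagonal entries $1$, since $\Sigma$ vanishes on $\pi$ and $\pi$ is a shortest path. So the coefficient is $\pm1$, and $\EE|F|^{-1/2}\le C^{n+1}$ by Lemma~\ref{lem:poly}.

Let $W$ be the compression of $G_{B\setminus N}(E)$ to $N'$. It is real symmetric; let $w_j$ be its eigenvalues. By Weyl's inequalities for singular values,
\[
|\det S|\le C^{n+1}\prod_j(1+|w_j|)\le C^{n+1}|\det(1+iW)| .
\]
Moreover
\[
\det(1+iW)=\frac{\det(H_{B\setminus N}-E+i\1_{N'})}{\det(H_{B\setminus N}-E)} .
\]
Fix the potential outside $N'$. The denominator is a multiaffine polynomial in $(V_u)_{u\in N'}$. The numerator is the value of the same polynomial at $(V_u+i)_{u\in N'}$, so it is bounded by $C^{n+1}$ times the largest coefficient. Lemma~\ref{lem:poly} gives $\EE|\det S|^{1/2}\le C^{n+1}$. We conclude by the Cauchy--Schwarz inequality.
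\end{proof}

For the open sample we need only neighboring sites.

\begin{lemma}\label{lem:edge}
Let $y\in Q$ and let $x$ be a neighbor of $y$. For $t\ge C$,
\[
\PI\big(|M(x,y;E)|<t^{-2d-3}\big)\le CL^dt^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $N$ consist of $y$ and its $2d$ neighbors, so that $N\subset\Lambda$. Write $M(x,y)=F/\det S$ as above. The row and column of $\Sigma$ at $y$ vanish, so the coefficient of $\prod_{u\in N\setminus\{x,y\}}V_u$ in $F$ is $\pm1$. Hence $\PI(|F|<1/t)\le Ct^{-1/2}$. By \eqref{eq:weak}, outside a set of probability $CL^d/t$ we have $\|\Sigma\|\le t$, and then $|\det S|\le Ct^{2d+1}$.
\end{proof}

\section{Decay rate of the Green function}\label{sec:rate}

Fix $E\in J$. If $B\subset B'$ are finite, $G_B(x,y)-G_{B'}(x,y)$ is the sum of $G_B(x,u)G_{B'}(u',y)$ over the edges from $u\in B$ to $u'\in B'\setminus B$. By (A2), its moment of order $s/2$ is exponentially small in the distance from $x$ to the complement of $B$. So
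\[
G(x,y;E)=\lim_{B\uparrow\ZZ^d}G_B(x,y;E)
\]
exists in probability, and almost surely along centered cubes. The limit is symmetric, is covariant under translations and symmetries of the lattice, and solves $(H-E)G(\cdot,x)=\delta_x$.

\begin{theorem}\label{thm:rate}
Assume (A1) and (A2). For every $E\in J$ there is a norm $\gamma_E$ on $\RR^d$, invariant under the symmetries of the lattice, such that almost surely
\[
\lim_{|y|\to\infty}\frac{-\log|G(0,y;E)|}{\gamma_E(y)}=1 .
\]
\end{theorem}

The process $-\log|G|$ is only approximately subadditive. Ergodic theorems for such processes go back to Derriennic \cite{derriennic}. Our error depends on all three points involved, so we give a direct proof. Its second step adapts the proof of Kingman's theorem by Katznelson and Weiss \cite{kw} and Steele \cite{steele}.

\begin{proof}
Set $X(x,y)=-\log|G(x,y)|$ and
\[
D(x,y,x')=\big(X(x,x')-X(x,y)-X(y,x')\big)_+ .
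\]
By Fatou's lemma, Lemma~\ref{lem:lower}, (A2) and \eqref{eq:triangle} give
\begin{equation}\label{eq:tails}
\EE e^{X(x,y)/4}\le C^{|x-y|+1},\qquad\EE e^{-sX(x,y)}\le Ce^{-\mu|x-y|},\qquad\PP(D>t)\le Ce^{-t},
\end{equation}
uniformly in the points. By the Borel--Cantelli lemma, almost surely, for all large $r$ and all $x,y,x'$ of norm at most $r$,
\begin{equation}\label{eq:log}
D(x,y,x')\le C\log r,\qquad-C\log r\le X(x,y)\le C|x-y|+C\log r .
\end{equation}

We have $\EE X(0,u+u')\le\EE X(0,u)+\EE X(0,u')+C$. Hence $\gamma_E(u)=\lim_n\EE X(0,nu)/n$ exists for $u\in\ZZ^d$. It is subadditive, homogeneous and invariant under the symmetries of the lattice. By \eqref{eq:tails} and Jensen's inequality, $c|u|\le\gamma_E(u)\le C|u|$. So $\gamma_E$ extends to a norm.

Fix $u\ne0$ and write $X_{m,n}=X(mu,nu)$ and $D_{l,m,n}=D(lu,mu,nu)$. The shift by $u$ is ergodic.

\smallskip
\emph{Step 1: $\limsup X_{0,n}/n\le\gamma_E(u)$.} For $l\ge1$ set
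\[
D^*_l=\sup_{k\ge1}\frac1k\sum_{i=0}^{k-1}D_{i2^l,\,(i+1/2)2^l,\,(i+1)2^l}.
\]
By the maximal ergodic inequality in $L^2$, $\EE D_l^*\le C$. So $\sum_l2^{-l}D_l^*<\infty$ almost surely.

Fix $q$. Split $[0,n]$ into dyadic intervals according to the binary expansion of $n$, the largest first. Then bisect the intervals longer than $2^q$ repeatedly, until they have length $2^q$. By \eqref{eq:log}, the first splitting and the intervals shorter than $2^q$ contribute $O(\log^2n)$. The bisections of intervals of length $2^l$ contribute at most $n2^{-l}D_l^*$. Therefore
\[
X_{0,n}\le\sum_{i=0}^{\lfloor n2^{-q}\rfloor-1}X_{i2^q,(i+1)2^q}+n\sum_{l>q}2^{-l}D_l^*+O(\log^2n).
\]
Apply Birkhoff's theorem and let $q\to\infty$.

\smallskip
\emph{Step 2: $\gamma_-:=\liminf X_{0,n}/n\ge\gamma_E(u)$.} By \eqref{eq:log}, $\gamma_-\ge0$ and $X_{0,n}-X_{1,n}=O(\log n)$. So $\gamma_-$ is invariant, hence almost surely constant. Fix $\eps>0$ and $k\ge3$. Call $i$ \emph{good} if $X_{i,j}\le(\gamma_-+\eps)(j-i)$ for some $j\in[i+k,i+k']$. Choose $k'$ so that this has probability at least $1-\eps$.

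Walk from $0$ to $n$ as follows. From $i$, jump to the first such $j$ if $i$ is good and $i+k'\le n$. Otherwise step to $i+1$. Let $\mathcal A$ be the set of starting points of the moves. Then $\EE|\mathcal A|\le n/k+\eps n+k'$. Set
\[
Z_i=|X_{i,i+1}|+\sup_{j>i}\big(D_{0,i,j}-2\log(j-i)\big)_+ .
\]
By \eqref{eq:tails} and a union bound over $j$, $\EE Z_i^2\le C$. For each move from $i\ge1$ to $j$ we have $X_{0,j}\le X_{0,i}+X_{i,j}+D_{0,i,j}$. Summing over the moves,
\[
X_{0,n}\le\Big(\gamma_-+\eps+\frac{2\log k}k\Big)n+\sum_{i\in\mathcal A}Z_i .
\]
The last sum has mean at most $C(n\,\EE|\mathcal A|)^{1/2}$, by the Cauchy--Schwarz inequality. Taking expectations and letting $n\to\infty$,
\[
\gamma_E(u)\le\gamma_-+\eps+\frac{2\log k}{k}+C\Big(\frac1k+\eps\Big)^{1/2}.
\]
Let $\eps\to0$ and $k\to\infty$.

\smallskip
\emph{Step 3: uniformity in the direction.} Fix a large integer $q$. For large $y$, let $n=\lfloor|y|/q\rfloor$ and let $u$ be a lattice point closest to $y/n$. Then $u$ ranges over a finite set and $|y-nu|\le C|y|/q$. By \eqref{eq:log},
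\[
|X(0,y)-X(0,nu)|\le C|y|/q+C\log|y| .
\]
Steps 1 and 2 give $\limsup|X(0,y)-\gamma_E(y)|/|y|\le C/q$, and $q$ is arbitrary.
\end{proof}

We now estimate the amplitude on the boundary of a wave emitted at $x\in Q$:
\[
\beta_x(E)=\Big(\sum_{w\in\partial_-}G_Q(w,x;E)^2\Big)^{1/2}.
\]

\begin{lemma}\label{lem:beta}
For every $\eps>0$, $\ \sup_{x\in Q}\PI\big(|\log\beta_x(E)+L\,\dd(x/L)|>\eps L\big)\to0$.
\end{lemma}

\begin{proof}
First take $E=E_0$. The identities \eqref{eq:block} pass to the limit $B\uparrow\ZZ^d$. By (A2), with probability $1-o(1)$ all entries of $G$ and $G_Q$ on $\Lambda$ are at most $L^C$. Then
\[
L^{-C}\max_{w\in\partial_+}|G(w,x)|\le\beta_x(E_0)\le L^C\max_{w\in\partial}|G(w,x)| .
\]
Both $\partial_+$ and $\partial$ are at bounded Hausdorff distance from $\partial(L\Omega)$. So Theorem~\ref{thm:rate} and translation invariance give the claim at $E_0$, uniformly in $x$.

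Now fix $E\in I$, $E\neq E_0$, and let $h=E-E_0$. Passing from $E_0$ to $E$ amounts to replacing $V_y$ by $V_y-h$ at every $y\in Q$. We do so one site at a time. Given the potential at the other sites, $\beta_x^2$ is a nonnegative polynomial of degree at most two in $V_y$, divided by the square of an affine function. Almost surely it is not identically zero, since by Lemma~\ref{lem:lower} it is a nonzero rational function of $V$. Thus $\log\beta_x$ is a constant plus at most two terms $\pm\log|V_y-\alpha|$ with $\alpha\in\CC$. Uniformly in $\alpha$,
\[
\EE\Big|\log\frac{|V_y-h-\alpha|}{|V_y-\alpha|}\Big|\le2\sup_{\alpha'\in\RR}\EE\log\Big(1+\frac{|h|}{|V_y-\alpha'|}\Big)\le C|h|\log\frac1{|h|}.
\]
Summing over $y$ gives $\EE|\log\beta_x(E)-\log\beta_x(E_0)|\le C\log L$, which is $o(L)$.
\end{proof}

\section{Radiation from the boundary}

The quantity $\Im M(x,x;E)$ measures the flux sent to infinity by a source at $x$. We show that it is at least the square of the boundary amplitude, up to a subexponential factor.

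\begin{proposition}\label{pro:rad}
For every $b>0$, outside a set of $\PI$-probability $O(L^{-b})$,
\begin{equation}\label{eq:rad}
\Im M(x,x;E)\ge e^{-L^{1/3}}|M(x,w;E)|^2\qquad\text{for all }x\in\Lambda,\ w\in\partial .
\end{equation}
\end{proposition}

Set $\ell=L^{1/4}$. For $v\in\{-1,1\}^d$, let $\mathcal C_v$ be the closed cone of vectors making an angle at most $1/(2\sqrt d)$ with $v$. We use two consequences of (A4).

\begin{lemma}\label{lem:geom}
Let $w\in\partial$.
\begin{itemize}
\item[(i)] There are $u\in Q$ and $v\in\{-1,1\}^d$ such that $|u-w|\le C\ell$, the lattice ball of center $u$ and radius $\ell$ lies in $Q$, and $\Lambda\cap(u+\mathcal C_v)$ lies within distance $C\ell$ of $w$.
\item[(ii)] Every $y\in\Lambda$ is joined to $w$ by a path of length at most $C(|y-w|+1)$, each edge of which has an endpoint in $Q$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The set $L\Omega$ is convex and contains a ball of radius $cL$ around $0$. So we find $u$ by moving from $w$ a distance $C\ell$ towards $0$. Let $\mathbf n$ be the outer unit normal of a supporting hyperplane at a point of $\partial(L\Omega)$ nearest to $w$. Then $\mathbf n\cdot(y-u)\le C\ell$ for all $y\in\Lambda$. Choose $v$ with $v_j\mathbf n_j\ge0$ for all $j$. Then $\mathbf n\cdot v/|v|\ge d^{-1/2}$, so $\mathbf n\cdot\xi\ge|\xi|/(2\sqrt d)$ for $\xi\in\mathcal C_v$. The claim follows.

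(ii) This is clear for a box. In the $C^1$ case, a site of $\partial_+$ is one step away from $Q$. From a site of $Q$ near the boundary, move in the coordinate direction closest to the inner normal. This path stays in $Q$ and, after a bounded number of steps, is at distance at least $2d$ from $\partial(L\Omega)$. By convexity, two such sites are joined in $Q$ by a lattice path which follows the segment between them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:rad}]
Write $R=R(E)$ and $\Pi=(R-R^*)/2i\ge0$. Fix $w\in\partial$ and take $u,v$ as in Lemma~\ref{lem:geom}. Let $f$ be the function $f_v(\cdot-u)$ of Lemma~\ref{lem:packet}, set to zero outside the ball of center $u$ and radius $\ell$. The function $f_v$ decays faster than any power, and the kernel of the free resolvent grows at most linearly (Lemma~\ref{lem:free}). So the truncation causes errors which are $O(L^{-\infty})$, that is, smaller than any power of $L$. Lemmas~\ref{lem:packet} and \ref{lem:geom} give
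\begin{equation}\label{eq:packet}
c\le\langle f,\Pi f\rangle\le C,\qquad(R^*f)(y)=O(L^{-\infty})\quad\text{for }y\in\Lambda,\ |y-w|>C\ell .
\end{equation}

Consider the scattering state $\Psi=U\Pi f$, where $U=(1+RV)^{-1}$. From \eqref{eq:M} we get $(M-M^*)/2i=U\Pi U^*$. The Cauchy--Schwarz inequality for the form $\Pi$ yields
\begin{equation}\label{eq:optical}
|\Psi(x)|^2=|\langle U^*\delta_x,\Pi f\rangle|^2\le C\,\Im M(x,x).
\end{equation}
It remains to bound $\Psi(x)$ from below.

Let $t=L^q$ with $q$ large. By \eqref{eq:weak}, Lemma~\ref{lem:edge} and \eqref{eq:triangle2}, the following hold outside a set of probability $L^{C}t^{-1/2}$, where $C$ does not depend on $q$:
\begin{itemize}
\item[(a)] $\|M\|\le t$;
\item[(b)] $|M(y,y')|\ge t^{-2d-3}$ for every edge $\{y,y'\}$ with an endpoint in $Q$;
\item[(c)] $|\Psi(y')|\ge t^{-1}|M(y',y)|\,|\Psi(y)|$ for all $y,y'\in\Lambda$.
\end{itemize}
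Since $\Pi f=\Psi+RV\Psi$, we have
\[
c\le\langle f,\Pi f\rangle=\langle f+VR^*f,\Psi\rangle .
\]
As $U=1-MV$, (a) gives $\|\Psi\|\le L^Ct$. By \eqref{eq:packet}, the sites at distance more than $C\ell$ from $w$ contribute $o(1)$ to the last scalar product. Since $\|f+VR^*f\|\le L^C$, there is $y\in\Lambda$ with $|y-w|\le C\ell$ and $|\Psi(y)|\ge L^{-C}$.

Apply (b) and (c) along the path from $y$ to $w$ given by Lemma~\ref{lem:geom}. Then apply (c) once more, from $w$ to $x$. We obtain
\[
|\Psi(x)|\ge L^{-C}t^{-C\ell}\,|M(x,w)|\qquad\text{for all }x\in\Lambda .
\]
Since $\ell\log t=o(L^{1/3})$, this and \eqref{eq:optical} give \eqref{eq:rad} for the given $w$. Take a union bound over $w$, and choose $q$ large in terms of $b$.
\end{proof}

\section{The resonance attached to an eigenvalue}

\begin{proposition}\label{pro:direct}
There is $\kappa\ge d+2$ such that the following holds with probability $1-o(1)$. For each eigenvalue $E_j\in I$ of $H_Q$, the disc $\{|z-E_j|<L^{-\kappa}\}$ contains exactly one resonance $z_j$, counted with multiplicity. Moreover
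\[
|z_j-E_j|\le e^{-\sqrt L},\qquad\log|\Im z_j|=-2L\,\dd(x_j/L)+o(L).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:beta}, there is a sequence $\eps_L\to0$, with $\eps_L\ge L^{-1/4}$, for which its conclusion holds with $\eps=\eps_L$. If $\dd(x/L)<2\eps_L$, set $\mathcal G_x=\emptyset$. Otherwise let $\mathcal G_x$ be the set of $(V,E)$ which satisfy \eqref{eq:loc} with $B=Q$, \eqref{eq:rad}, and
\[
\|(1+VR(E))^{-1}\|\le L^p,\qquad|\log\beta_x(E)+L\,\dd(x/L)|\le\eps_LL .
\]
Increasing $p$ if necessary, \eqref{eq:M}, \eqref{eq:weak} and Proposition~\ref{pro:rad} give $L^{-d}\sum_x\PI(\mathcal G_x^c)\to0$. By Lemma~\ref{lem:average}, it suffices to treat an eigenvalue $E=E_j$ for which there is a site $x$ with $\psi_j(x)\ne0$ and $(V^x,E)\in\mathcal G_x$.

In the rest of the proof, $G_Q$, $M$ and $\beta=\beta_x(E)$ refer to the potential $V^x$. Note that $\beta\le\exp(-L^{3/4})$. Set
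\[
g(z)=G_Q(x,x;z),\qquad m(z)=M(x,x;z),\qquad\alpha=V_x-V_x' .
\]
Evaluating \eqref{eq:rankone} at $x$ gives $1+\alpha g(E)=0$. In particular $\alpha\ne0$ and $|g(E)|\ge c$. Since $g'(E)=\|G_Q(E)\delta_x\|^2\ge g(E)^2$,
\begin{equation}\label{eq:gprime}
c\le g'(E)\le L^C .
\end{equation}
By \eqref{eq:R} and Neumann series, $H_Q-z$ and $1+V^xR(z)$ have inverses of norm at most $L^C$ on a disc of radius $L^{-C}$ around $E$. By Cauchy's estimates, the first two derivatives of $G_Q$ and $M$ are bounded by $L^C$ on the disc of half that radius. There, the formula for the determinant of a rank one perturbation gives
\[
\frac{\det(1+VR(z))}{\det(1+V^xR(z))}=1+\alpha m(z)=\alpha\big(m(z)-g(E)\big).
\]
So the resonances of $H_L$ in this disc are the zeros of $m(z)-g(E)$, with the same multiplicities.

By \eqref{eq:block}, the function $h=m-g$ equals $\varphi^tM_{++}\varphi$, where $\varphi(z)=\1_{\partial_+}\Delta G_Q(z)\delta_x$. We have $\|\varphi(z)\|\le C\beta+L^C|z-E|$. Therefore
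\[
|h(E)|\le L^C\beta^2,\qquad|h'(z)|\le L^C(\beta+|z-E|),
\]
and so
\begin{equation}\label{eq:taylor}
m(z)-g(E)=h(E)+g'(E)(z-E)+O\big(L^C(\beta+|z-E|)\,|z-E|\big).
\end{equation}
If $\kappa$ is large, the term $g'(E)(z-E)$ dominates on the circle $|z-E|=L^{-\kappa}$. By Rouch\'e's theorem there is exactly one zero $z_j$ inside. By \eqref{eq:taylor}, first $|z_j-E|\le L^C\beta^2$, and then
\[
z_j-E=-\frac{h(E)}{g'(E)}+O(L^C\beta^3).
\]

Since $g(E)$ is real, $\Im h(E)=\Im m(E)$. By \eqref{eq:block}, $\beta\le L^C\max_{w\in\partial}|M(x,w;E)|$. So \eqref{eq:rad} gives $\Im m(E)\ge L^{-C}e^{-L^{1/3}}\beta^2$. The error $L^C\beta^3$ is negligible in comparison, and with \eqref{eq:gprime} we conclude that
\[
e^{-2L^{1/3}}\beta^2\le-\Im z_j\le L^C\beta^2 .
\]
Finally $\log\beta=-L\,\dd(x_j/L)+o(L)$, because $|x-x_j|\le C\log L$.
\end{proof}

\section{Absence of other narrow resonances}

\begin{proposition}\label{pro:converse}
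Let $\kappa>0$. With probability $1-o(1)$, every narrow resonance $z$ with $|\Re z-E_0|\le aL^{-d}/2$ is at distance less than $L^{-\kappa}$ from $\sigma(H_Q)$.
\end{proposition}

\begin{proof}
Let $\eta=e^{-\sqrt L}$ and let $\mathcal E$ be the event that some resonance $z$ violates the conclusion. On $\mathcal E$, consider a real $E$ with $|E-\Re z|\le\eta$ which is not itself a resonance. The matrix $1+VR(z)$ is singular, so $1+VR(E)$ has a singular value at most $L^C\eta$ by \eqref{eq:R}. By \eqref{eq:M}, $\|M(E)\|\ge L^{-C}/\eta$. On the other hand $\|G_Q(E)\|\le2L^\kappa$. So \eqref{eq:block} shows that
\[
M_*:=\max_{u,u'\in\partial_+}|M(u,u';E)|\ge\tau:=L^{-C}/\eta ,
\]
where $C$ now depends on $\kappa$. These energies $E$ form a subset of $I$ of measure $2\eta$. Hence
\begin{equation}\label{eq:fubini}
\PP(\mathcal E)\le\frac{|I|}{2\eta}\,\PI(M_*\ge\tau)\le L^C\tau\,\PI(M_*\ge\tau).
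\end{equation}
We must therefore improve the bound \eqref{eq:weak} by a large power of $L$.

Consider first a diagonal entry. By \eqref{eq:schur}, $M(u,u)=(V_u-\zeta_u)^{-1}$, where $\zeta_u$ does not depend on $V_u$. Integrating over $V_u$,
\[
\PI\big(|M(u,u)|\ge\tau/2\big)\le C\tau^{-1}\,\PI(\Im\zeta_u\le2/\tau).
\]
Now $\Im\zeta_u=\Im M(u,u)/|M(u,u)|^2$. By Proposition~\ref{pro:rad} with $x=w=u$, this is at least $e^{-L^{1/3}}>2/\tau$ outside a set of probability $O(L^{-b})$, for every $b$.

Suppose next that $|M(u,u')|\ge\tau$ for some $u\ne u'$, while $|M(u,u)|$ and $|M(u',u')|$ are less than $\tau/2$. The compression of $M$ to $\{u,u'\}$ has a determinant of modulus at least $\frac34|M(u,u')|^2$. So both diagonal entries of its inverse have modulus at most $1/\tau$. By \eqref{eq:schur}, these entries are $V_u-\zeta$ and $V_{u'}-\zeta'$, where $\zeta$ and $\zeta'$ depend on neither $V_u$ nor $V_{u'}$. This event thus has probability at most $C\tau^{-2}$.

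Summing over $u$ and $u'$, \eqref{eq:fubini} gives $\PP(\mathcal E)=O(L^{C-b})+O(L^C\eta)$. It remains to take $b$ large.
\end{proof}

\section{Application to strong disorder}\label{sec:appl}

Let $V_0$ be uniform on $[-\lambda,\lambda]$. If $\lambda$ is large enough in terms of $d$, then (A2) holds with $J=(-2d,2d)$ \cite{am,aw}. The density of states exists and is positive at almost every energy of $J$ \cite{hm}. So (A3) holds for almost every $E_0\in J$.

\begin{corollary}
For this model, Theorem~\ref{THM} holds at almost every $E_0\in(-2d,2d)$. If $\Omega=(-1,1)^d$ and $\gamma_1=\gamma_{E_0}(e_1)$, then
\[
\nu(dy)=\frac d{\gamma_1}\Big(1-\frac y{\gamma_1}\Big)^{d-1}\1_{[0,\gamma_1]}(y)\,dy .
\]
\end{corollary}

\begin{proof}
By convexity and invariance under reflections, $\gamma(\xi)\ge\gamma_1|\xi|_\infty$, with equality on the axes. Hence $\dd(\xi)=\gamma_1(1-|\xi|_\infty)$.
\end{proof}

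The number $1/\gamma_1$ is the localization length along an axis, in the following sense.

\begin{proposition}
Assume (A1) and (A2). Almost surely, every eigenfunction $\psi\in\ell^2(\ZZ^d)$ of $H$ with eigenvalue $E\in J$ satisfies $-\log|\psi(y)|/\gamma_E(y)\to1$ as $|y|\to\infty$.
\end{proposition}

\begin{proof}
Fix $x$. Let $\mathcal B_x$ be the set of $E\in J$ which are eigenvalues of $\Delta+V^x$, or for which the function $G(\cdot,x;E)$ associated with $V^x$ fails to exist or to decay as in Theorem~\ref{thm:rate}. By Fubini's theorem $\mathcal B_x$ is almost surely Lebesgue null, and it does not depend on $V_x$. The bound \eqref{eq:average} also holds for $B=\ZZ^d$. So, almost surely, no eigenfunction with $\psi(x)\neq0$ has its eigenvalue in $\mathcal B_x$. As in \eqref{eq:rankone}, such an eigenfunction is then a multiple of $G(\cdot,x;E)$.
\end{proof}

\appendix

\section{The free resolvent}

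The symbol of $\Delta$ is $e(k)=2\sum_j\cos k_j$, $k\in\TT^d$. Its critical values are the thresholds. For $\Im z>0$, the kernel of $(\Delta-z)^{-1}$ is $r(x-y;z)$, where
\[
r(x;z)=(2\pi)^{-d}\int_{\TT^d}\frac{e^{ik\cdot x}}{e(k)-z}\,dk .
\]
Both lemmas below are standard.

\begin{lemma}\label{lem:free}
For small $\theta>0$, $r(x;\cdot)$ extends analytically to $\{|z-E_0|<c\theta\}$. The bound $|r(x;z)|\le C\theta^{-1}e^{C\theta|x|}$ holds on this disc, and also for $z=E+i0$ with $|E-E_0|\le c$.
\end{lemma}

Taking $\theta=1/L$ and using Cauchy's estimates on a smaller disc gives \eqref{eq:R}. Taking $\theta=c/(1+|x|)$ gives $|r(x;E+i0)|\le C(1+|x|)$.

\begin{proof}
Replace each $k_j$ by $\tilde k_j=k_j+2i\theta\sin k_j$. Then
\[
\Im e(\tilde k)=-2\sum_j\sin k_j\,\sinh(2\theta\sin k_j)\le-\theta|\nabla e(k)|^2,\qquad\Re e(\tilde k)=e(k)+O(\theta^2).
\]
For $\Im z>0$ the deformation meets no pole, so the integral is unchanged. Since $E_0$ is not a critical value, for each $k$ either $|\nabla e(k)|$ or $|e(k)-E_0|$ is bounded below. Hence $|e(\tilde k)-z|\ge c\theta$ for the stated values of $z$.
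\end{proof}

\begin{lemma}\label{lem:packet}
For each $v\in\{-1,1\}^d$ there is a function $f_v$ on $\ZZ^d$, decaying faster than any power, such that, uniformly for $E$ near $E_0$:
\begin{itemize}
\item[(i)] $c\le\Im\langle f_v,(\Delta-E-i0)^{-1}f_v\rangle\le C$;
\item[(ii)] $|((\Delta-E+i0)^{-1}f_v)(x)|\le C_n(1+|x|)^{-n}$ for all $n$ and all $x\notin\mathcal C_v$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $k^0$ with $\cos k_j^0=E_0/2d$ and $v_j\sin k_j^0>0$ for all $j$. Then $e(k^0)=E_0$, and $-\nabla e(k^0)$ is a positive multiple of $v$. Let $f_v(x)=\int\chi(k)e^{ik\cdot x}dk$, where $\chi$ is smooth, is supported in a small neighborhood of $k^0$, and satisfies $\chi(k^0)=1$.

The quantity in (i) is a positive constant times the integral of $|\chi|^2/|\nabla e|$ over the surface $\{e=E\}$. This proves (i). For (ii), write
\[
((\Delta-E+i\eta)^{-1}f_v)(x)=-i\int_0^\infty e^{-\eta t-itE}\int\chi(k)e^{i(k\cdot x+te(k))}\,dk\,dt .
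\]
If the support of $\chi$ is small enough, then $|x+t\nabla e(k)|\ge c(|x|+t)$ on it, for all $x\notin\mathcal C_v$ and $t\ge0$. Repeated integration by parts bounds the inner integral by $C_n(1+|x|+t)^{-n-2}$. Integrate in $t$ and let $\eta\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{am} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993), 245--278.

\bibitem{aw} M. Aizenman and S. Warzel, \emph{Random Operators: Disorder Effects on Quantum Spectra and Dynamics}, Graduate Studies in Mathematics 168, Amer. Math. Soc., 2015.

\bibitem{derriennic} Y. Derriennic, \emph{Un th\'eor\`eme ergodique presque sous-additif}, Ann. Probab. 11 (1983), 669--677.

\bibitem{gk} F. Germinet and F. Klopp, \emph{Spectral statistics for random Schr\"odinger operators in the localized regime}, J. Eur. Math. Soc. 16 (2014), 1967--2031.

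\bibitem{gs} I. Goldsheid and S. Sodin, \emph{Lower bounds on Anderson-localised eigenfunctions on a strip}, Comm. Math. Phys. 392 (2022), 125--144.

\bibitem{hm} P. D. Hislop and P. M\"uller, \emph{A lower bound for the density of states of the lattice Anderson model}, Proc. Amer. Math. Soc. 136 (2008), 2887--2893.

\bibitem{kw} Y. Katznelson and B. Weiss, \emph{A simple proof of some ergodic theorems}, Israel J. Math. 42 (1982), 291--296.

\bibitem{kn} R. Killip and F. Nakano, \emph{Eigenfunction statistics in the localized Anderson model}, Ann. Henri Poincar\'e 8 (2007), 27--36.

\bibitem{klopp} F. Klopp, \emph{Resonances for large one-dimensional ``ergodic'' systems}, Anal. PDE 9 (2016), 259--352.

\bibitem{kottos} T. Kottos, \emph{Statistics of resonances and delay times in random media: beyond random matrix theory}, J. Phys. A 38 (2005), 10761--10786.

\bibitem{ks} H. Kunz and B. Shapiro, \emph{Resonances in a one-dimensional disordered chain}, J. Phys. A 39 (2006), 10155--10160.

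\bibitem{minami} N. Minami, \emph{Local fluctuation of the spectrum of a multidimensional Anderson tight binding model}, Comm. Math. Phys. 177 (1996), 709--725.

\bibitem{molchanov} S. A. Molchanov, \emph{The local structure of the spectrum of the one-dimensional Schr\"odinger operator}, Comm. Math. Phys. 78 (1981), 429--446.

\bibitem{sw} B. Simon and T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986), 75--90.

\bibitem{steele} J. M. Steele, \emph{Kingman's subadditive ergodic theorem}, Ann. Inst. H. Poincar\'e Probab. Statist. 25 (1989), 93--98.

\bibitem{sznitman} A.-S. Sznitman, \emph{Shape theorem, Lyapounov exponents, and large deviations for Brownian motion in a Poissonian potential}, Comm. Pure Appl. Math. 47 (1994), 1655--1688.

\bibitem{zerner} M. P. W. Zerner, \emph{Directional decay of the Green's function for a random nonnegative potential on $\ZZ^d$}, Ann. Appl. Probab. 8 (1998), 246--280.

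\end{thebibliography}

\end{document}
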